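\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\B{\mathcal B}
\newcommand\ball[1]{\mathbf B(#1)}
\newcommand\CC{\mathcal C}
\newcommand\W{\mathcal W}
\newcommand\Rep{\mathcal R}
\newcommand\F{\mathcal F}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\Stab{Stab}
\let\le\leqslant
\let\ge\geqslant

\title[The exact rate of genericity]{On the exact rate of genericity of pseudo-Anosov braids and mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

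\begin{abstract}
We determine how quickly pseudo-Anosov elements become generic. For every finite generating set of a braid group or a mapping class group, the elements which are not pseudo-Anosov have growth rate exactly $\max(\sqrt\lambda,\mu)$, where $\lambda$ is the growth rate of the group and $\mu$ is the largest growth rate of a curve stabilizer. For the braid group on $n$ strands with Garside's generators, of growth rate $\lambda_n$, we find their proportion in the ball of radius $l$ up to a bounded factor: it is $\lambda_n^{-l/2}$ for $n=3,4$, and $l\,(\lambda_{n-1}/\lambda_n)^l$ for $n\ge5$. The main step is to show that a geodesic which advances slowly in the curve graph can be cut into pieces, most of which are close to curve stabilizers.
\end{abstract}
\maketitle

\section{Introduction}

Caruso and Wiest \cite{CW} proved that, when the braid group $\B_n$ is generated by the simple braids, the proportion of non-pseudo-Anosov braids in the ball of radius $l$ decays exponentially with $l$. They asked about other generating sets and other groups, and this has since been settled. For mapping class groups, Cumplido and Wiest \cite{CuW} obtained a positive proportion of pseudo-Anosov elements. Yang \cite{Y2} proved exponential genericity for proper actions with a strongly contracting element, under a mild hypothesis. Choi \cite{Ch1} and Ding, Mart\'inez-Granado and Zalloum \cite{DMZ} proved it for special generating sets. Choi \cite{Ch2,Ch3} then proved genericity for all generating sets. Finally, Ding and Yang \cite{DY} proved exponential genericity for all finite generating sets of all acylindrically hyperbolic groups.

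These theorems leave the rate of decay undetermined, and our purpose is to compute it. The \emph{growth rate} of a subset $Y$ of a group with a finite generating set is $\limsup_l\#(Y\cap\ball l)^{1/l}$, where $\ball l$ is the ball of radius $l$ around $1$. There are two evident supplies of elements which are not pseudo-Anosov: the stabilizer of a curve, and the conjugates of a Dehn twist. On the exponential scale they account for everything.

\begin{theorem}\label{T:main}
Let $G$ be either a finite index subgroup of the mapping class group of an orientable surface of genus $g$ with $p$ punctures, $3g+p\ge4$, or a braid group $\B_n$, $n\ge3$. Fix any finite generating set. Let $\lambda$ be the growth rate of $G$, and let $\mu$ be the largest growth rate of the stabilizer of an essential simple closed curve. Then the set of elements which are not pseudo-Anosov has growth rate exactly
\[\max(\sqrt\lambda,\mu).\]
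In the first case, if moreover $\mu<\sqrt\lambda$, their proportion in $\ball l$ is of the order of $\lambda^{-l/2}$.
\end{theorem}

Here two sequences are \emph{of the same order}, written $\asymp$, if their ratio stays between two positive constants. In the situation of \cite{CW} we obtain the exact order for all $n$. Let $\lambda_n$ be the growth rate of $\B_n$ with respect to the simple braids.

\begin{theorem}\label{T:garside}
Generate $\B_n$ by the simple braids. The proportion of braids in $\ball l$ which are not pseudo-Anosov is of the order of
\[
\lambda_n^{-l/2}\quad\text{if } n=3,4,\qquad\qquad l\,\Bigl(\frac{\lambda_{n-1}}{\lambda_n}\Bigr)^{l}\quad\text{if } n\ge5 .
\]
Moreover $\lambda_{n-1}/\lambda_n\le 2/(n-1)$.
\end{theorem}

For $n=3,\dots,8$ the base of the exponential is about $0.707$, $0.428$, $0.291$, $0.242$, $0.207$, $0.181$. As a by-product, we show that mapping class groups have purely exponential growth for every finite generating set, which answers a question of Choi \cite{Ch3} for these groups.

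The closest earlier work is \cite{DY}. There it is shown that elements with small displacement in a hyperbolic space grow more slowly than the group, and the remaining exceptions are handled by shortening conjugates. We follow this division, and Lemmas \ref{L:meet} and \ref{L:back} are quantitative counterparts of the recurrence and anchored length estimates of \cite{DY}. The principal new point is Proposition~\ref{P:slow}, which identifies the growth rate of the elements with small displacement. Its proof combines Petyt's cubical model \cite{Pet} with the coarse differentiation of Eskin, Fisher and Whyte \cite{EFW}, which was brought to mapping class groups in \cite{EMR}.

Section~\ref{S:def} collects definitions and known results. Proposition~\ref{P:slow} is stated in Section~\ref{S:slow} and proved in Section~\ref{S:proof}. We deduce Theorem~\ref{T:main} in Section~\ref{S:rate} and Theorem~\ref{T:garside} in Section~\ref{S:garside}. Section~\ref{S:further} contains the by-product and the questions that we leave open.

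\section{Definitions}\label{S:def}

Let $\Sigma$ be a surface as in Theorem~\ref{T:main}, and let $G$ be a finite index subgroup of $\Mod(\Sigma)$ with a finite symmetric generating set $S$. We write $|g|$ and $d_S$ for the word length and the word metric, and $N(l)$ for the number of elements of $\ball l$ which are not pseudo-Anosov. A \emph{path} is a finite sequence in $G$ whose consecutive terms are at distance at most $1$.

The letter $C$ denotes constants which depend only on $G$, $S$ and choices made once and for all. Constants written $C'$, or hidden in $O(\cdot)$, may also depend on auxiliary parameters such as $\eps$. Both may change from line to line.

\subsection{Subsurface projections}
A \emph{domain} is an isotopy class of connected essential subsurfaces other than a pair of pants. We allow $\Sigma$ itself and annuli; the boundary of an annulus means its core. We write $U\subsetneq W$ if $U\ne W$ lies in $W$ and is not an annulus parallel to $\partial W$. A multicurve \emph{cuts} $U$ if it cannot be isotoped off $U$.

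Fix a marking of $\Sigma$, and let $\pi_U(g)$ be the projection of its image under $g$ to the curve graph $\CC(U)$. Distances between projections are denoted by $d_U$, and $[g,h]_U$ is a geodesic from $\pi_U(g)$ to $\pi_U(h)$. Put $[r]_K=r$ if $r\ge K$, and $[r]_K=0$ otherwise. Fix a finite set $\Rep$ of representatives for the $G$-orbits of multicurves. The following facts hold for a suitable constant $K_0$.

\begin{itemize}
\item[(P1)] \cite{MM1,MM2} The graphs $\CC(U)$ are uniformly hyperbolic, and $d_U\le Cd_S+C$. Disjoint multicurves which cut $U$ have $C$-close projections. If $V\subsetneq W$ and a curve $\alpha\in\pi_W(g)$ cuts $V$, then $d_V(\alpha,g)\le C$.
\item[(P2)] \cite{MM2} If $U\subsetneq W$ and $d_U(g,h)\ge K_0$, then some vertex of $[g,h]_W$ does not cut $U$.
\item[(P3)] If $d_U(g,h)\ge K_0$ and $\partial U$ cuts $V$, then $\pi_V(\partial U)$ is $C$-close to $[g,h]_V$. This is (P2) when $U\subsetneq V$, and follows from Behrstock's inequality \cite{Beh} otherwise.
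\item[(P4)] \cite{MM2} For $K\ge K_0$, the distance $d_S(g,h)$ equals $\sum_U[d_U(g,h)]_K$ up to multiplicative and additive constants depending on $K$.
\item[(P5)] \cite[\S3]{BKMM} For $K\ge K_0$, every multicurve $m$ and every $g\in G$, there is $f\in G$ with $f^{-1}m\in\Rep$ and $d_S(g,f)\le C'\sum_V[d_V(g,m)]_K+C'$. The sum runs over the domains cut by $m$, and $C'$ depends only on $K$.
\item[(P6)] \cite[Theorem A]{Pet} There are a CAT(0) cube complex $Q$, with the combinatorial metric on its vertices, and a quasi-isometry $\Psi\colon Q^{(0)}\to G$ which is quasimedian for the median of \cite{BM}. Thus, for every domain $U$, the map $\pi_U\Psi$ sends the median of three vertices $C$-close to a centre of the triangle formed by their images.
\end{itemize}
A termwise inequality $d_V\le a_V+b_V+C$ can be summed in (P4) or (P5) after raising the threshold, and we do so without comment.

The subsurface \emph{filled} by finitely many domains is their union in minimal position, together with the complementary discs and once-punctured discs. A multicurve which cuts none of the domains can be isotoped off it. We also use the following observation.
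\begin{itemize}
\item[(F)] If $Z$ is filled by $U_1,\dots,U_k$ and $\partial Z$ cuts $V$, then some $\partial U_i$ cuts $V$.
\end{itemize}
Indeed, otherwise $V$ lies in some $U_i$ or is disjoint from all of them, and in neither case does $\partial Z$ cut it.

\subsection{Braids}
We use the usual notation of Garside theory \cite{EM,CW}: the half twist $\Delta=\Delta_n$, the prefix order $\preccurlyeq$ with meet $\wedge$, and the left normal form $\Delta^px_1\cdots x_r$, of infimum $p$, supremum $p+r$ and canonical length $r$. The group $\B_n/\langle\Delta^2\rangle$ has finite index in the mapping class group of the sphere with $n+1$ punctures. Our convention is that sliding a curve $c$ along a braid $y$ produces $y^{-1}c$. By \cite{BGN}, if $c$ and $y^{-1}c$ are both round, then so is $(y\wedge\Delta^i)^{-1}c$ for every $i\in\mathbb Z$.

Let $b_n(l)$ be the number of braids $x$ with $1\preccurlyeq x\preccurlyeq\Delta^l$. We have $b_2(l)=l+1$, and we put $\lambda_2=1$. For $n\ge3$, the number of braids of infimum $0$ and canonical length $l$ is of the order of $\lambda_n^l$, with $\lambda_n>1$ \cite{Car}. Hence $b_n(l)\asymp\lambda_n^l$. The number $\lambda_n$ is the dominant eigenvalue of the matrix $M_n$ of Dehornoy \cite{Deh}, who computed
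\begin{equation}\label{E:table}
\lambda_3=2,\quad\lambda_4=3+\sqrt6,\quad\lambda_5\approx18.72,\quad\lambda_6\approx77.4,\quad\lambda_7\approx374,\quad\lambda_8\approx2067 .
\end{equation}

\section{Slow elements}\label{S:slow}

We treat two settings at the same time. Each comes with a family $\W$ of domains, a graph $X$ and a subgroup $A<G$. A multicurve is \emph{admissible} if none of its complementary components belongs to $\W$. Theorem~\ref{T:main} uses only the first setting.

\smallskip
\emph{Setting I.} The group $G$ and the set $S$ are arbitrary, $\W=\{\Sigma\}$, $X=\CC(\Sigma)$ and $A=\{1\}$. Every nonempty multicurve is admissible.

\smallskip
\emph{Setting II.} Here $G=\B_n/\langle\Delta^2\rangle$ with $n\ge5$, generated by the simple braids and their inverses. A curve is \emph{small} if it bounds a twice-punctured disc in the sphere, that is, if it surrounds $2$ or $n-1$ strands. Its other side is a \emph{big} domain. The family $\W$ consists of $\Sigma$ and the big domains, so the only nonempty multicurves which are not admissible are the single small curves.

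The vertices of $X$ are the admissible multicurves. Its edges correspond to adding a curve, removing a curve, or a flip move, as in \cite[\S3.1]{Vok}. The round curves around the first $2$ and the first $n-1$ strands represent the two orbits of small curves, and we put them in $\Rep$. Their union $m_0$ is admissible. The group $A=\langle\sigma_1^2,\Delta_{n-1}^2\rangle$ is generated by the twists about them, and it fixes $m_0$. Linking numbers show that $\#(A\cap\ball l)$ grows at most polynomially.

\smallskip
In both settings $X$ has the following properties.
\begin{itemize}
\item[(X1)] It is hyperbolic. For large $K$, its metric $d_X$ equals $\sum_{U\in\W}[d_U]_K$ up to multiplicative and additive constants depending on $K$. The projections $\pi_U$, $U\in\W$, are uniformly coarsely Lipschitz on $X$.
\item[(X2)] If $p$ lies on a geodesic of $X$ from $p_0$ to $p_1$, and $U\in\W$, then $\pi_U(p)$ is $C$-close to $[p_0,p_1]_U$.
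\end{itemize}
In Setting I this is just the hyperbolicity of $\CC(\Sigma)$. In Setting II, the domains cut by every vertex of $X$ are exactly those of $\W$. None of them is an annulus and no two are disjoint, so (X1) is \cite[Theorem 1.1, Corollaries 1.2 and 1.5]{Vok}. By \cite[Theorem 4.4]{BHS}, any two vertices are joined by a uniform quasi-geodesic whose projections are uniform unparametrized quasi-geodesics. The Morse lemma then gives (X2).

Fix a vertex $o$ of $X$ and write $d_X(g,h)=d_X(go,ho)$. Gromov products $(g|h)_z$ are always taken in $X$. Let $\nu$ be the largest growth rate of the stabilizer of an admissible multicurve. In Setting I we have $\nu=\mu$, because the stabilizer of a multicurve virtually fixes each component.

\begin{prop}\label{P:slow}
For every $\nu'>\nu$ there is $\eps>0$ such that, for each fixed $D\ge0$,
\[\#\{x\in\ball l : d_X(1,x)\le\eps l+D\}=O(\nu'^{\,l}).\]
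\end{prop}

The rate $\nu$ cannot be lowered, since the stabilizer of an admissible multicurve has bounded orbits in $X$.

\section{Linked points and the proof of Proposition~\ref{P:slow}}\label{S:proof}

\subsection{Linked points}
Given a geodesic $\sigma$ of $X$, parametrized by arc length from $0$, let $t(g)$ be the parameter of a point of $\sigma$ nearest to $go$. There is $\kappa\ge1$, independent of $\sigma$, such that $t$ changes by at most $\kappa$ at each step of a path.

\begin{definition}
For $K\ge1$, two elements $g,h$ are \emph{$K$-linked} if $g^{-1}h\in\ball K\,A\,\ball K$.
\end{definition}

Such elements satisfy $d_X(g,h)\le CK$. In Setting I they satisfy $d_S(g,h)\le2K$.

\begin{lemma}\label{L:window}
There is a constant $R\ge\kappa$ with the following property. Suppose that $d_S(a,b)$ and $d_S(a',b')$ are at most $M$, where $M\ge1$. Suppose also that, for some geodesic $\sigma$ and some $s$,
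\[t(a),t(a')\le s\qquad\text{and}\qquad t(b),t(b')\ge s+R .\]
Then $a$ and $a'$ are $CM$-linked.
\end{lemma}

\begin{proof}
The geodesics $[ao,bo]$ and $[a'o,b'o]$ pass $C$-close to $p=\sigma(s)$ and then to $q=\sigma(s+R)$. By (X1), taking $R$ large, we find $U\in\W$ with $d_U(p,q)$ as large as we wish. By (X2), both $[a,b]_U$ and $[a',b']_U$ pass $C$-close to $\pi_U(p)$ and then to $\pi_U(q)$, where $C$ does not depend on $R$. So we may assume that $d_U(a,b),d_U(a',b')\ge K_0$, and that $[a,a']_U$ and $[b,b']_U$ are more than $2$ apart. We claim that
\begin{equation}\label{E:window}
d_V(a,a')\le d_V(a,b)+d_V(a',b')+C\qquad\text{for }V=U\text{ and all }V\subsetneq U.
\end{equation}
For $V=U$, go from $a$ to $a'$ through $\pi_U(p)$. For $V\subsetneq U$, the vertices of $\CC(U)$ which do not cut $V$ form a set of diameter at most $2$. By (P2), one of $d_V(a,a')$ and $d_V(b,b')$ is less than $K_0$, and \eqref{E:window} follows. If $U=\Sigma$, then (P4) gives $d_S(a,a')\le CM$, and we are done.

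Otherwise $U$ is big. Let $c=\partial U$, and let $T$ be the twist about $c$. For every $V$ cut by $c$, (P3) gives
\begin{equation}\label{E:window2}
d_V(a,c)\le d_V(a,b)+C,\qquad d_V(a',c)\le d_V(a',b')+C .
\end{equation}
By (P4) and (P5) there is $f$ with $d_S(a,f)\le CM$ and $f^{-1}Tf\in A$. The only domain not covered by \eqref{E:window} or \eqref{E:window2} is the annulus around $c$. Choose $j$ so that $a''=T^ja$ and $a'$ have $C$-close projections to it. Inequality \eqref{E:window} still holds with $a''$ in place of $a$ on the left. If $c$ cuts $V$, then $d_V(a'',a')\le d_{T^{-j}V}(a,c)+d_V(c,a')$, and $T$ permutes the domains cut by $c$. Thus (P4) gives $d_S(a'',a')\le CM$. Finally
\[a^{-1}a'=(a^{-1}f)(f^{-1}T^jf)(f^{-1}a)(a''^{-1}a').\qedhere\]
\end{proof}

\begin{lemma}\label{L:meet}
Let $D\ge8R$. Suppose that two paths of length at most $T$ both start in $\{t\le s\}$ and end in $\{t\ge s+D\}$. Then they contain $(CT/D)$-linked points, one on each path, at which $s<t\le s+D$.
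\end{lemma}

\begin{proof}
Put $m=\lfloor D/2R\rfloor$. For $1\le k\le m$, let $\tau_k$ and $\tau'_k$ be the first times at which the two paths reach $\{t\ge s+2kR\}$. At these times $t\le s+(2k+1)R$. For some $k<m$, both $\tau_{k+1}-\tau_k$ and $\tau'_{k+1}-\tau_k'$ are at most $2T/(m-1)\le CT/D$. Apply Lemma~\ref{L:window} to the corresponding four points.
\end{proof}

In Setting I, every geodesic path issuing from $1$ is called \emph{preferred}. In Setting II, represent $x$ by a normal form $\Delta^px_1\cdots x_k$ with $p\in\{0,-1\}$. Its \emph{preferred} path is given by $\gamma(0)=1$ and $\gamma(i)=\Delta^px_1\cdots x_i$; if $k=0$ it has at most one step. This path is geodesic, since $\Delta^{-1}x_1$ is the inverse of a simple braid. We extend preferred paths beyond their endpoint as constants.

\begin{lemma}\label{L:convex}
If $\gamma$ is preferred and $\gamma(r),\gamma(r')$ are $K$-linked, then $d_X(\gamma(r),\gamma(i))\le CK$ for $r\le i\le r'$.
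\end{lemma}

\begin{proof}
In Setting I the subpath has length at most $2K$. In Setting II, put $z=x_{r+1}\cdots x_{r'}$ and $e=\lceil K\rceil+2$. We can write $z=byb'$ in $\B_n$, where $1\preccurlyeq b,b'\preccurlyeq\Delta^e$ and $y$ preserves $m_0$. We have $by\preccurlyeq z\preccurlyeq by\Delta^e$ and $b\Delta^{j-e}\preccurlyeq\Delta^j\preccurlyeq b\Delta^j$ for all $j$. Therefore
\[b\,(y\wedge\Delta^{j-e})\ \preccurlyeq\ z\wedge\Delta^j\ \preccurlyeq\ b\,(y\wedge\Delta^{j-e})\,\Delta^e .\]
So $x_{r+1}\cdots x_{r+j}=z\wedge\Delta^j$ is within word distance $e$ of $b(y\wedge\Delta^{j-e})$. By \cite{BGN}, the multicurve $(y\wedge\Delta^{j-e})^{-1}m_0$ is round. There are finitely many round multicurves, so $d_X(1,y\wedge\Delta^{j-e})\le C$.
\end{proof}

\begin{lemma}\label{L:back}
Let $\gamma$ be a preferred path ending at $x\in\ball l$.
\begin{enumerate}
\item If $r\le i\le r'$, then $(\gamma(r)|\gamma(r'))_{\gamma(i)}\le C\sqrt{r'-r}$.
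\item If $L$ is a power of $2$, then $\sum_{i\ge0}d_X\bigl(\gamma(iL),\gamma((i+1)L)\bigr)\le d_X(1,x)+Cl/\sqrt L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\beta$ be the Gromov product, which we may assume large, and let $T=r'-r$. Take $\sigma$ from $\gamma(i)o$ to $\gamma(r)o$. The two subpaths issuing from $\gamma(i)$ start at $t=0$ and end in $\{t\ge\beta-C\}$. Lemma~\ref{L:meet}, with $s=D=\beta/3$, provides $(CT/\beta)$-linked points $\gamma(j),\gamma(j')$ with $j<i<j'$ and $t(\gamma(j))>\beta/3$. Lemma~\ref{L:convex} gives $\beta/3-C\le CT/\beta$, as required.

(2) Call the sum $D(L)$. It equals $d_X(1,x)$ when $L\ge l$. For $L<l$, part (1) gives $D(L)-D(2L)\le\lceil l/2L\rceil\,C\sqrt L\le Cl/\sqrt L$. Sum the geometric series.
\end{proof}

\subsection{Monotone sequences}
Let $Z_K(a,b)$ be the subsurface filled by the domains $U$ with $d_U(a,b)\ge K$. The pair $(a,b)$ is \emph{$K$-thick} if some component of $Z_K(a,b)$ belongs to $\W$. Equivalently, $Z_K(a,b)$ contains a member of $\W$.

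\begin{lemma}\label{L:thin}
Let $K\ge K_0$. If $(a,b)$ is not $K$-thick, then $a^{-1}b\in\ball{C'}\Stab(m)\ball{C'}$ for some admissible $m\in\Rep$, where $C'$ depends only on $K$.
\end{lemma}

\begin{proof}
Put $Z=Z_K(a,b)$. If $Z$ is empty, use (P4). Otherwise $m=\partial Z$ is a nonempty multicurve. Let $V$ be cut by $m$. Then $d_V(a,b)<K$. By (F), the boundary of some $U$ with $d_U(a,b)\ge K$ cuts $V$, and this boundary is disjoint from $m$. By (P3) and (P1),
\begin{equation}\label{E:thin}
d_V(a,m)\le C'\qquad\text{and}\qquad d_V(b,m)\le C'.
\end{equation}

If $m$ is not admissible, then it is a small curve, bounding a big domain $W$, and $Z$ is the annulus around it. In that case add to $m$ a curve of $\pi_W(a)$. The new multicurve is admissible. Each additional domain $V$ which it cuts satisfies $V=W$ or $V\subsetneq W$, and $d_V(a,b)<K$. So \eqref{E:thin} persists, by (P1).

By (P5), $a$ and $b$ are $C'$-close to elements $f$ and $f'$ with $f^{-1}m=f'^{-1}m\in\Rep$. Then $f^{-1}f'$ stabilizes this multicurve.
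\end{proof}

A sequence $q_0,\dots,q_N$ in $G$ is \emph{monotone} if $\pi_U(q_j)$ is $E$-close to $[q_i,q_k]_U$ for all domains $U$ and all $i\le j\le k$. The constant $E$ is fixed by the next lemma. In each $\CC(U)$, a monotone sequence thus runs along $[q_0,q_N]_U$ in the right order, up to a bounded error. We refer to $(q_i,q_{i+1})$ as \emph{step~$i$}.

\begin{lemma}\label{L:straight}
There is a pseudometric $d'\le Cd_S+C$ on $G$ with the following property. For any $z_0,\dots,z_N\in G$ there are a monotone sequence $q_0,\dots,q_N$, whose endpoints are $C$-close to $z_0$ and $z_N$, elements $a_i,b_i\in G$, and numbers $e_i\ge0$, such that
\begin{gather*}
\sum_i e_i=\sum_i d'(z_i,z_{i+1})-d'(z_0,z_N),\\
d_S(z_i,a_i)\le Ce_i+C,\qquad d_S(z_{i+1},b_i)\le Ce_i+C,\\
d_U(a_i,b_i)\le d_U(q_i,q_{i+1})+C\quad\text{for every domain }U.
\end{gather*}
\end{lemma}

\begin{proof}
Let $d'$ be the pullback of the metric of $Q$ by a quasi-inverse of $\Psi$. We regard the $z_i$ as vertices of $Q$, work with the median $\operatorname{med}$ of $Q$, and apply $\Psi$ at the end. Define
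\[q_0=z_0,\qquad q_{i+1}=\operatorname{med}(q_i,z_{i+1},z_N).\]
A hyperplane separates $q_i$ from $z_0$ if and only if it separates both $z_N$ and some $z_k$, $k\le i$, from $z_0$. Hence $q_N=z_N$, and the $q_i$ lie in order on a geodesic. Moreover, each hyperplane between $q_i$ and $q_{i+1}$ has $z_i$ on the side of $q_i$ and $z_{i+1}$ on the side of $q_{i+1}$.

Let $e_i=d'(z_i,z_{i+1})-d'(q_i,q_{i+1})$ be the number of other hyperplanes between $z_i$ and $z_{i+1}$. The formula for $\sum e_i$ follows. Put
\[a_i=\operatorname{med}(z_i,z_{i+1},q_i),\qquad b_i=\operatorname{med}(z_i,z_{i+1},q_{i+1}).\]
Every hyperplane between $z_i$ and $a_i$, or between $b_i$ and $z_{i+1}$, is one of these $e_i$ hyperplanes.

By (P6), the sequence $(q_i)$ is monotone for a uniform $E$. Also by (P6), $\pi_U(a_i)$ and $\pi_U(b_i)$ are $C$-close to the nearest point projections of $\pi_U(q_i)$ and $\pi_U(q_{i+1})$ to $[z_i,z_{i+1}]_U$. Such projections increase distances by at most $C$.
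\end{proof}

\begin{lemma}\label{L:thick}
There is a constant $K\ge K_0$ such that every monotone sequence $q_0,\dots,q_N$ has at most $Cd_X(q_0,q_N)+C$ steps which are $K$-thick.
\end{lemma}

\begin{proof}
We first prove the following, for all $K$ above a suitable constant $K_1$ and all $W\in\W$:
\begin{equation}\label{E:thick}
\#\{i : W\text{ is a component of }Z_K(q_i,q_{i+1})\}\le C\bigl(d_W(q_0,q_N)+1\bigr).
\end{equation}
By monotonicity, at most $d_W(q_0,q_N)$ steps have $d_W(q_i,q_{i+1})\ge K$. For each of the other steps counted in \eqref{E:thick}, choose $U_i\subsetneq W$ with $d_{U_i}(q_i,q_{i+1})\ge K$, and a component $\alpha_i$ of $\partial U_i$ which is not peripheral in $W$. Monotonicity gives $d_{U_i}(q_0,q_N)\ge K_0$. By (P2), $\alpha_i$ is disjoint from, or equal to, some vertex $c$ of a fixed geodesic $[q_0,q_N]_W$.

Let $r$ bound the length of strictly decreasing chains of essential subsurfaces of $\Sigma$. It suffices to show that one vertex $c$ cannot serve for a set $I$ of $3^{r+1}$ steps. Let $Y(I)$ be the subsurface filled by the annuli around the $\alpha_i$, $i\in I$. Divide $I$ into three consecutive thirds $I_1,I_2,I_3$. If $Y(I_1)$ or $Y(I_3)$ is smaller than $Y(I)$, replace $I$ by that third and repeat. After at most $r$ replacements we have $Y(I_1)=Y(I_3)=Y(I)$.

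This subsurface can be isotoped off $c$, so it has a boundary curve $\beta$ which is not peripheral in $W$. Take $i\in I_2$. As $W$ is a component of $Z_K(q_i,q_{i+1})$, the curve $\beta$ cuts some $V$ with $d_V(q_i,q_{i+1})\ge K$. By (F), there are $k\in I_1$ and $k'\in I_3$ such that $\alpha_k$ and $\alpha_{k'}$ cut $V$. Both are disjoint from $\beta$, so $d_V(\alpha_k,\alpha_{k'})\le C$. On the other hand, by (P3) their projections are $C$-close to $[q_k,q_{k+1}]_V$ and $[q_{k'},q_{k'+1}]_V$ respectively. Since $k<i<k'$, monotonicity gives $d_V(\alpha_k,\alpha_{k'})\ge K-C$. This is absurd for large $K$, and \eqref{E:thick} is proved.

This settles Setting I. In Setting II, choose $K$ so large that $d_U(q_i,q_{i+1})\ge K$ implies $d_U(q_j,q_k)\ge K_1$ whenever $j\le i<k$. List in order the steps $i$ for which $Z_K(q_i,q_{i+1})$ has a big component $W_i$. If $i<i'$ are consecutive in this list and $W_i\ne W_{i'}$, then $Z_{K_1}(q_i,q_{i'+1})=\Sigma$, because two distinct big domains fill $\Sigma$. Taking every other such change, we obtain steps of a monotone subsequence. By \eqref{E:thick} for $\Sigma$, the number of changes, and hence of distinct $W_i$, is at most $Cd_\Sigma(q_0,q_N)+C$. Now add up \eqref{E:thick} over $\Sigma$ and these domains, and use (X1).
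\end{proof}

\subsection{The count}
\begin{proof}[Proof of Proposition~\ref{P:slow}]
Fix $\nu<\nu''<\nu'$ and a small $\theta\in(0,1)$. The constants $C$ below may depend on $\nu'$, but not on $\theta$. Put $J=\lceil\theta^{-2}\rceil$. Let $L_0\ge1/\theta$ be a large power of $2$, and put $L_{j+1}=L_j^4$ and $\eps=\theta/L_J$. We may assume that $l$ is a multiple of $L_J$ and that $D\le\eps l$.

Let $x$ belong to the set to be counted, with preferred path $\gamma$. The numbers
\[\Lambda_j=\sum_{0\le i<l/L_j}d'\bigl(\gamma(iL_j),\gamma((i+1)L_j)\bigr)\]
lie in $[0,Cl]$ and do not increase with $j$. So $\Lambda_j-\Lambda_{j+1}\le C\theta^2l$ for some $j<J$. Put $L=L_j$ and $z_i=\gamma(iL)$. Divide $\gamma$ into blocks of length $L^4$, and apply Lemma~\ref{L:straight} to the points $z_i$ of each block. Altogether $\sum e_i\le C\theta^2l$.

Call an index $i$ \emph{bad} if $e_i>\theta L$ or if $(q_i,q_{i+1})$ is $K$-thick, with $K$ as in Lemma~\ref{L:thick}. At most $C\theta l/L$ indices are bad for the first reason. By Lemmas \ref{L:thick} and \ref{L:back}(2), the number of those which are bad for the second reason is at most
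\[C\bigl(2\eps l+l/L^2+l/L^4\bigr)\le C\theta l/L .\]

The element $x$ is the product of the $l/L$ increments $y_i=z_i^{-1}z_{i+1}\in\ball L$. If $i$ is bad, there are at most $e^{CL}$ possibilities for $y_i$. If $i$ is not bad, then $(a_i,b_i)$ is not $(K+C)$-thick. Lemma~\ref{L:thin} then gives
\[y_i\in\ball{C\theta L}\,\bigl(\Stab(m)\cap\ball{L+C\theta L}\bigr)\,\ball{C\theta L}\]
for some admissible $m\in\Rep$. If $L_0$ is large enough, this leaves at most $e^{C\theta L}\nu''^{\,L}$ possibilities. Taking into account the choices of $j$ and of the bad indices, the number of elements $x$ is at most
\[J\,2^{\,l/L_0}\,e^{C\theta l}\,\nu''^{\,l}.\]
For small $\theta$ this is $O(\nu'^{\,l})$.
\end{proof}

\section{The growth rate of non-pseudo-Anosov elements}\label{S:rate}

The next two lemmas hold in both settings. We write $\|x\|=\min_pd_X(p,xp)$, the minimum being taken over the vertices of $X$. If $x$ is periodic or preserves an admissible multicurve, then it has bounded orbits, and hyperbolicity gives $\|x\|\le C$.

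\begin{lemma}\label{L:mid}
Every path of length $T$ from an element $g$ to $xg$ contains a point $z$ with $d_X(z,xz)\le\|x\|+C\log(T+2)$.
\end{lemma}

\begin{proof}
We use two standard properties of hyperbolic spaces. The midpoint of $[go,xgo]$ is displaced by $x$ by at most $\|x\|+C$. Every point of a geodesic is within $C\log(T+2)$ of any path of length at most $CT$ with the same endpoints.
\end{proof}

\begin{lemma}\label{L:last}
For every $\eps\in(0,1)$ there are $K$ and $C'$ with the following property. Let $\gamma,\gamma'$ be paths from $1$ to $u,u'$. Let $\gamma(r),\gamma'(r')$ be $K$-linked, with $r+r'$ maximal, and let $T$ be the total length of the two remaining subpaths. Then $d_X(\gamma(r),u)$ and $d_X(\gamma'(r'),u')$ are at most $d_X(u,u')+\eps T+C'$.
\end{lemma}

\begin{proof}
Take $K=C/\eps$, with the constant $C\ge1$ of Lemma~\ref{L:meet}. Let $\sigma$ go from $\gamma(r)o$ to $uo$, and let $\beta$ be its length. Both remaining subpaths start in $\{t\le CK\}$ and end in $\{t\ge\beta-d_X(u,u')-C\}$. If these two bounds differed by at least $\eps T+8R$, then Lemma~\ref{L:meet} would give a later $K$-linked pair. This bounds $\beta$. The other estimate is symmetric.
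\end{proof}

For the rest of this section we are in Setting I.

\begin{prop}\label{P:count}
For every $\mu'>\mu$ we have
\[\frac1C\,\#\ball{l/2}\ \le\ N(l)\ \le\ C'\sum_{0\le k\le l/2}\#\ball k\;\mu'^{\,l-2k}.\]
\end{prop}

\begin{proof}
For the upper bound, choose $\eps$ so that Proposition~\ref{P:slow} holds for $\mu'$ and $4\eps$, and take $K$ from Lemma~\ref{L:last}. Let $x\in\ball l$ not be pseudo-Anosov, so that $\|x\|\le C$. Let $\gamma$ be a geodesic from $1$ to $x$, and put $\gamma'(i)=x^{-1}\gamma(|x|-i)$. Among the pairs with $r+r'\le|x|$ for which $\gamma(r)$ and $\gamma'(r')$ are $K$-linked, choose one with $r+r'$ maximal. This cuts $\gamma$ into three parts:
\[x=uhv,\qquad u=\gamma(r),\qquad v^{-1}=\gamma'(r'),\qquad |vu|\le2K .\]

Put $T=|h|$. The middle part goes from $u$ to a point within $2K$ of $xu$. By Lemma~\ref{L:mid}, it contains a point $\gamma(i)$ with $d_X(\gamma(i),x\gamma(i))\le\eps T+C'$. Apply Lemma~\ref{L:last} to $\gamma|_{[0,i]}$ and $\gamma'|_{[0,|x|-i]}$, which end at $\gamma(i)$ and $x^{-1}\gamma(i)$. The pair $(r,r')$ is maximal for these paths too. We obtain
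\[d_X(1,h)\le4\eps|h|+C'.\]
Let $k=\min(r,r')$. There are $O(\#\ball k)$ choices for $(u,v)$, since each of $u$ and $v$ determines the other up to $O(1)$ choices. By Proposition~\ref{P:slow}, there are $O(\mu'^{\,l-2k})$ choices for $h$.

For the lower bound, fix $f_0,f_1,f_2\in G$ such that the geodesic between the curves $c_1=f_1o$ and $c_2=f_2o$ is very long and has its midpoint $C$-close to $f_0o$. For each $g\in G$ there is $j\in\{1,2\}$ such that $[o,gc_j]$ passes $C$-close to $gf_0o$. Assign to $g$ the pair $(j,gc_j)$. If $g$ and $g'$ receive the same pair, then Lemma~\ref{L:window} applies to $(gf_0,gf_j)$ and $(g'f_0,g'f_j)$ along $[o,gc_j]$, and shows that $d_S(g,g')\le C$.

Hence there are at least $\#\ball k/C$ distinct curves $gc_j$ with $g\in\ball k$. Let $T_j\in G$ be a nontrivial power of the twist about $c_j$. Distinct curves $gc_j$ give distinct reducible elements $gT_jg^{-1}\in\ball{2k+C}$. As $\#\ball{k+1}\le C\,\#\ball k$, the lower bound follows.
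\end{proof}

To pass from growth rates to orders of magnitude we need the size of the balls.

\begin{prop}\label{P:pure}
If $\mu<\lambda$, then $\#\ball l\asymp\lambda^l$.
\end{prop}

\begin{proof}
Submultiplicativity gives $\#\ball l\ge\lambda^l$. Fix $\mu<\mu'<\lambda$, and take $\eps\le1$ from Proposition~\ref{P:slow}. Call $g$ \emph{brisk} if it has a geodesic word all of whose suffixes $w$ satisfy $d_X(1,w)\ge\eps|w|$. Let $n_k$ be the number of brisk elements of length $k$. If we remove from a geodesic word its longest suffix $w$ with $d_X(1,w)\le\eps|w|$, what remains is brisk. Thus the sphere of radius $l$ has $O(\sum_{k\le l}n_k\,\mu'^{\,l-k})$ elements, and it suffices to prove that $n_k=O(\lambda^k)$.

\emph{Step 1.} Let $g$ be brisk of length $k$, with corresponding geodesic $\gamma$, and put $p_j=\gamma(k-j)$. For $j\le j'\le\min(2j,k)$, Lemma~\ref{L:back}(1) gives
\[(p_j|p_{j'})_g=d_X(g,p_j)-(g|p_{j'})_{p_j}\ge\eps j-C\sqrt j .\]
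Apply the hyperbolic inequality for Gromov products along the chain $p_j,p_{2j},p_{4j},\dots,p_k=1$. This yields
\begin{equation}\label{E:brisk}
(p_j|1)_g\ge\min_{i\ge0}\bigl(\eps2^ij-C\sqrt{2^ij}-C(i+1)\bigr)\ge\eps j/2-C'.
\end{equation}

\emph{Step 2.} Let $g,g'$ be brisk of the same length $k$, with geodesics $\gamma,\gamma'$. Suppose that $go$ and $g'o$ are $C$-close to a geodesic $\sigma$ issuing from $o$. We claim that $D=t(g')-t(g)$ is at most $C'$.

Assume that $D$ is large. Put $j=\lceil D/2\kappa\rceil$, which is at most $k$, and $s=t(g)-\eps j/3$. By \eqref{E:brisk}, the last $j$ steps of $\gamma$ start in $\{t\le s\}$. In particular $s\ge0$. By \eqref{E:brisk} again, the last $\min(k,\lceil4D/\eps\rceil)$ steps of $\gamma'$ also start in $\{t\le s\}$. Lemma~\ref{L:meet}, applied to the interval $[s,t(g)]$, gives $C'$-linked points $\gamma(r),\gamma'(r')$ with $r\ge k-j$ and $t(\gamma'(r'))\le t(g)$. The last inequality forces $r'\le k-D/\kappa$. But $|r-r'|\le C'$, since both paths are geodesics from $1$. So $D/\kappa\le j+C'$, which proves the claim.

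\emph{Step 3.} We use the extension argument of \cite{Y1}. Let $f_1,f_2,f_3$ be high powers of three fixed, pairwise independent pseudo-Anosov elements of $G$. Given $g,h\in G$, at most one index $i$ has $(g^{-1}|f_i)_1>C$, and at most one has $(h|f_i^{-1})_1>C$. Here $C$ does not depend on the powers. For a remaining element $f=f_i$, the geodesic $[o,gfho]$ passes $C$-close to $go$ and then to $gfo$. If the powers are high enough, then $t(gf)\ge t(g)+R+1$ along it.

Consider the map $(g,h)\mapsto gfh$, where $g$ is brisk of length $k$ and $h\in\ball m$. Its fibres have bounded size. Indeed, in a given fibre the values $t(g)$ lie in an interval of length $C'$, by Step 2. If two of them differ by at most $1$, then the corresponding elements $g$ are $C'$-close, by Lemma~\ref{L:window}. Finally $g$ and $f$ determine $h$. Thus
\[n_k\,\#\ball m\le C'\,\#\ball{m+k+C'}\qquad\text{for all }k,m .\]
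Iterating this inequality with $k$ fixed gives $n_k\le C'\lambda^{k+C'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $G$ have finite index in $\Mod(\Sigma)$. By Proposition~\ref{P:count}, the growth rate of $N(l)$ is at least $\sqrt\lambda$ and at most $\max(\sqrt\lambda,\mu')$, for every $\mu'>\mu$. It is at least $\mu$, because curve stabilizers contain no pseudo-Anosov elements. If $\mu<\sqrt\lambda$, take $\mu'<\sqrt\lambda$. Propositions \ref{P:count} and \ref{P:pure} then give $N(l)\asymp\lambda^{l/2}$ and $\#\ball l\asymp\lambda^l$.

For $\B_n$, give $\B_n/\langle\Delta^2\rangle$ the image of the generating set. The projection maps the ball of radius $l$ onto the ball of radius $l$. Its fibres there have at most $Cl$ elements, as one sees from the exponent sum. So a subset of the quotient has the same growth rate as its preimage. The curve stabilizers and the set of non-pseudo-Anosov braids are such preimages.
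\end{proof}

\section{The exact order for Garside's generators}\label{S:garside}

In this section $G=\B_n/\langle\Delta^2\rangle$, generated by the simple braids and their inverses. Apart from the class of $\Delta$, the word length is the canonical length, so $\#\ball l\asymp\lambda_n^l$. A braid of canonical length $r\le l$ lies in the $l$-ball of $\B_n$ if and only if its infimum is in $[-l,l-r]$ (see \cite{CW}). Thus every element of $\ball l\subset G$ has between $l/2$ and $l+1$ lifts to that ball. It is therefore enough to prove Theorem~\ref{T:garside} in $G$.

\subsection{Stabilizers}
\begin{lemma}\label{L:stab}
Suppose that a round multicurve $m$ cuts the disc into pieces with $k_1,\dots,k_r$ holes, a hole being a puncture or an inner boundary curve. Then
\[\#(\Stab(m)\cap\ball l)\le C\prod_ib_{k_i}(l).\]
If $n\ge4$ and $c$ is a curve surrounding $2$ strands, then $\#(\Stab(c)\cap\ball l)\asymp l\lambda_{n-1}^l$.
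\end{lemma}

\begin{proof}
Since $b_k(l+1)\le Cb_k(l)$, it is enough to count pure braids $x$ preserving $m$ with $1\preccurlyeq x\preccurlyeq\Delta^{l}$. Such a braid is determined by its components in the groups $\B_{k_i}$. Each component is obtained by keeping one strand for each hole of the piece and deleting the others. Deleting strands takes simple braids to simple braids, so the component divides $\Delta_{k_i}^l$. This proves the upper bounds.

For the lower bound, start with a braid of $\B_{n-1}$ of infimum $0$ and supremum at most $l-1$. Multiply it by a simple braid so as to make it pure. This gives at least $\lambda_{n-1}^l/C$ braids $y\preccurlyeq\Delta_{n-1}^l$ of infimum $0$ or $1$, which are distinct modulo $\Delta_{n-1}^2$. Double the first strand of $y$, and let the two copies cross $j$ times, where $0\le j\le l$. Putting at most one of these crossings in each factor, we see that the result is a product of $l$ simple braids. It preserves the curve around the first two strands, and distinct pairs $(y,j)$ give distinct elements of $G$.
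\end{proof}

Every multicurve is in the orbit of a round one. So the stabilizer of a curve around $k$ strands has growth rate at most $\lambda_k\lambda_{n-k+1}$, and that of a small curve has $O(l\lambda_{n-1}^l)$ elements in $\ball l$. For $n\ge5$, the stabilizer of two disjoint small curves has growth rate at most $\lambda_{n-2}$.

\subsection{Comparing the growth rates}
The reduction to partitions in the next proof is due to Dehornoy \cite{Deh}. Its relation with symmetric functions appears in \cite{HNT}.

\begin{lemma}\label{L:ratio}
For $n\ge3$ we have $\frac{n-1}2\,\lambda_{n-1}\le\lambda_n\le n!/2$.
\end{lemma}

\begin{proof}
In a normal form, a factor other than $\Delta$ has two adjacent final strands which have not crossed. They cannot cross in the next factor, which leaves at most $n!/2$ choices for it. This gives the upper bound.

A composition $\alpha$ of $n$ divides the $n$ positions into consecutive blocks. Let $f_l(\alpha)$ be the number of left-weighted sequences of $l$ simple braids, $1$ and $\Delta$ being allowed, such that strands starting in the same block do not cross in the first factor. Thus $f_0=1$ and $f_l(1,\dots,1)=b_n(l)$.

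Encode the first factor by the word $w$ whose $j$th letter is the index of the block in which the strand ending at position $j$ starts. This is a bijection with the words of content $\alpha$. The strands ending at $j$ and $j+1$ cross exactly when $w_j>w_{j+1}$. Hence
\[f_l(\alpha)=\sum_{w\text{ of content }\alpha}f_{l-1}(\rho(w)),\]
where $\rho(w)$ lists the lengths of the maximal weakly increasing runs of $w$.

Under the Robinson--Schensted--Knuth correspondence, $\rho(w)$ depends only on the recording tableau. So $f_l(\alpha)$ is a combination of the Kostka numbers $K_{\pi\alpha}$, with nonnegative coefficients independent of $\alpha$. By the symmetry and dominance monotonicity of Kostka numbers \cite{Mac,Sta}, $f_l(\alpha)$ does not depend on the order of the parts. Moreover it does not decrease when two parts are replaced by a more balanced pair with the same sum.

Put $r=(n-1)/2$. We prove by induction on $l$ that, for compositions $\beta$ of $n-1$,
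\begin{equation}\label{E:ratio}
f_l(\beta,1)\ge r^lf_l(\beta),\qquad\qquad f_l(\beta^+)\ge\tfrac12r^lf_l(\beta).
\end{equation}
In the second inequality, $\beta$ is assumed to have a part $1$, and $\beta^+$ is obtained by changing it to $2$. The case $l=0$ is clear.

Let $w$ have content $\beta$. Insert a new largest letter in one of its $n$ gaps, and measure the resulting value of $f_{l-1}$ in units of $r^{l-1}f_{l-1}(\rho(w))$.
\begin{itemize}
\item The gap at the very beginning creates a run of length $1$. It contributes at least $1$.
\item A gap in the interior of a run of length $m$ replaces that run by a pair $(i+1,m-i)$, with $1\le i<m$. This pair is at least as balanced as $(m,1)$, so the gap contributes at least $1$.
\item The gap after a run of length $1$ turns it into a run of length $2$. It contributes at least $\frac12$.
\end{itemize}
Each run of length $m$ thus contributes at least $m/2$, and the total is at least $1+r$. Summing over $w$ gives the first inequality.

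For the second, put the part $1$ last, so that the largest letter occurs once in $w$, and insert a second copy of that letter. Every word of content $\beta^+$ is obtained exactly twice. The effect on the runs is the same as before, except in the gap just in front of the old copy. Discarding that gap leaves a total of at least $r$. This proves \eqref{E:ratio}, and in particular $b_n(l)\ge r^lb_{n-1}(l)$.
\end{proof}

\begin{lemma}\label{L:compare}
For $n\ge5$, the numbers $\sqrt{\lambda_n}$, $\lambda_{n-2}$ and $\lambda_k\lambda_{n-k+1}$, for $3\le k\le n-2$, are all smaller than $\lambda_{n-1}$.
\end{lemma}

\begin{proof}
For $\lambda_{n-2}$ use Lemma~\ref{L:ratio}. The table \eqref{E:table} gives $\lambda_{n-1}^2>\lambda_n$ for $n=5,6$, and also $\lambda_6^2>7!/2$. Since $(n-1)^2/4\ge n+1$ for $n\ge7$, Lemma~\ref{L:ratio} and induction give $\lambda_{n-1}^2>n!/2\ge\lambda_n$ for all $n\ge7$.

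It remains to show that $\lambda_a\lambda_b<\lambda_{a+b-2}$ for $3\le a\le b$. For $b\le4$ this is read off \eqref{E:table}. For $b\ge5$, Lemma~\ref{L:ratio} gives
\[\frac{\lambda_{a+b-2}}{\lambda_b}\ge P(a,b):=\frac{b(b+1)\cdots(a+b-3)}{2^{a-2}}\ge P\bigl(a,\max(a,5)\bigr).\]
For $a=3,\dots,8$ the right hand side is $2.5$, $7.5$, $26.25$, $189$, $1732.5$, $19305$, and exceeds $\lambda_a$. For $a\ge9$ we have $P(a,a)>a!/2\ge\lambda_a$, because $P(9,9)>253000>9!/2$ and
\[P(a+1,a+1)/P(a,a)=(2a-1)(a-1)/a\ge a+1.\qedhere\]
\end{proof}

\subsection{Removing the subexponential error}
For $n\ge5$, Theorem~\ref{T:main} now shows that $N(l)$ has growth rate $\lambda_{n-1}$. To find its order we pass to Setting II. An admissible multicurve contains either a curve which is not small, or two small curves. By Lemmas \ref{L:stab} and \ref{L:compare}, we can therefore fix $\rho$ with
\[\max(\sqrt{\lambda_n},\nu)<\rho<\lambda_{n-1}.\]

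\begin{lemma}\label{L:pairs}
There is $\eps>0$ such that, for each fixed $D$, the number of pairs $(u,u')$ with $|u|+|u'|\le l$ and $d_X(u,u')\le\eps l+D$ is $O(\rho^l)$.
\end{lemma}

\begin{proof}
Fix $\max(\sqrt{\lambda_n},\nu)<\rho'<\rho$ and a small $\theta>0$. Choose $\eps$ so that Proposition~\ref{P:slow} holds for $\rho'$ and $2\eps/\theta$. Lemma~\ref{L:last} cuts geodesics to $u$ and $u'$ as $u=u_1u_2$ and $u'=u'_1u'_2$. Here $u_1$ and $u_1'$ are $K$-linked, and $d_X(1,u_2),d_X(1,u_2')\le2\eps l+C'$.

Fix the lengths of the four pieces, in one of $O(l^4)$ ways. The shorter of $u_1,u'_1$ determines the other up to a number of choices polynomial in $l$. So there are at most $\rho'^{\,|u_1|+|u_1'|}$ times a polynomial in $l$ choices for this pair. If $|u_2|\ge\theta l$, Proposition~\ref{P:slow} leaves $O(\rho'^{\,|u_2|})$ choices for $u_2$. Otherwise there are at most $e^{C\theta l}$. The same holds for $u_2'$. The total is at most a polynomial times $e^{C\theta l}\rho'^{\,l}$, which is $O(\rho^l)$ for small $\theta$.
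\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:garside}]
The last assertion is in Lemma~\ref{L:ratio}. For $n=3$ we have $\mu=1<\sqrt2$, and for $n=4$ we have $\mu=2<\sqrt{\lambda_4}$. These two cases thus follow from Theorem~\ref{T:main}. For $n\ge5$, Lemma~\ref{L:stab} gives $N(l)\ge l\lambda_{n-1}^l/C$, and we must prove the converse inequality. Take $\eps$ from Lemma~\ref{L:pairs}.

We first count the elements $x\in\ball l$ with
\begin{equation}\label{E:almost}
\|x\|\le\eps l/2+C'.
\end{equation}
By Lemma~\ref{L:mid}, a geodesic from $1$ to $x$ contains a point $u$ with $d_X(u,xu)\le\eps l+C'$. The pair $(u,x^{-1}u)$ determines $x$ and satisfies the conditions of Lemma~\ref{L:pairs}. So there are $O(\rho^l)$ such elements. They include all periodic elements and all elements preserving an admissible multicurve.

Any other reducible $x$ preserves a small curve $c$, which bounds a big domain $W$. Let $M$ be a large integer. Let $\F$ be the set of boundaries of big domains $U$ with $d_U(1,g)\ge K_0$ for some $g\in\ball M$. It is finite, by (P4). Say that $z\in G$ is \emph{close} if $z^{-1}c\in\F$. We make two observations.

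\smallskip
(a) If a path of length $T$ from $z$ to $z'$ has no close interior point, then $d_W(z,z')\le K_0T/M+C$. Indeed, after its first step the path divides into pieces of length at most $M$, each starting at a point which is not close. Each piece moves by less than $K_0$ in $\CC(W)$.

\smallskip
(b) If $z^{-1}c$ and $z'^{-1}c$ lie in $\F\cup\Rep$, then $d_X(z,z')\le Cd_W(z,z')+C'$, where $C$ does not depend on $M$. Indeed, $c$ cuts every $U\in\W\setminus\{W\}$, and $d_U(z,z')\le d_U(z,c)+d_U(c,z')$. For a fixed large threshold $K$, the sum $\sum_U[d_U(z,c)]_K$ is finite and depends only on $z^{-1}c$, and likewise for $z'$. Now use (X1).

\smallskip
Let $\gamma$ be a geodesic from $1$ to $x$, and suppose first that it has no close point. As $\Stab(c)$ acts coboundedly on $\CC(W)$, there is $f$ with $f^{-1}c\in\Rep$ and $d_W(1,f)\le C$. Since $x$ preserves $W$, we have $d_W(f,xf)\le d_W(1,x)+C$. By (a) and (b),
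\[\|x\|\le d_X(f,xf)\le Cl/M+C'.\]
For $M$ large enough, $x$ satisfies \eqref{E:almost} and has already been counted.

Otherwise write $x=uhv$, where $u$ and $uh$ are the first and last close points of $\gamma$. Put $T=|u|+|v|$. Closeness is invariant under left multiplication by $x^{\pm1}$, so $v^{-1}=x^{-1}uh$ is close. Follow $\gamma$ backwards from $u$ to $1$, and then follow $x^{-1}\gamma$ backwards from $1$ to $v^{-1}$. This path has length $T$ and no close interior point. By (a) and (b), $d_X(u,v^{-1})\le\eps T+C'$ for $M$ large enough. For a given $T$, Lemma~\ref{L:pairs} leaves $O(\rho^T)$ choices for $(u,v)$.

The element $h\in\ball{l-T}$ takes the curve $(uh)^{-1}c\in\F$ to the curve $u^{-1}c\in\F$. So it lies in one of finitely many cosets of stabilizers of small curves, and there are $O(l\lambda_{n-1}^{l-T})$ choices for it. As $\rho<\lambda_{n-1}$, we conclude that
\[N(l)=O\Bigl(\rho^l+\sum_{T=0}^l\rho^T\,l\,\lambda_{n-1}^{l-T}\Bigr)=O(l\lambda_{n-1}^l).\qedhere\]
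\end{proof}

\section{Further consequences and questions}\label{S:further}

\subsection{Purely exponential growth}
The proofs above do not use exponential genericity. By the theorem of Ding and Yang \cite{DY}, the non-pseudo-Anosov elements always have growth rate less than $\lambda$, so $\mu<\lambda$ for every finite generating set. Proposition~\ref{P:pure} therefore applies in all cases.

\begin{corollary}
For every finite index subgroup of $\Mod(\Sigma)$ and every finite generating set, $\#\ball l\asymp\lambda^l$.
\end{corollary}

This is the mapping class group case of the question on purely exponential growth in \cite{Ch3}; see \cite{DY2} for related results. It is also the hypothesis under which \cite{DY} proves that the conjugacy growth series is transcendental. That conclusion now holds for these groups with any finite generating set.

\subsection{Questions}
When $\mu\ge\sqrt\lambda$ and the generating set is arbitrary, we have determined the growth rate of $N(l)$ but not its order. Let $s(l)$ be the number of elements of $\ball l$ which stabilize one of the curves in $\Rep$. Is $N(l)$ always of the order of $\sum_{k\le l/2}\lambda^k\,s(l-2k)$? This holds when $\mu<\sqrt\lambda$, and for $\B_n/\langle\Delta^2\rangle$ with Garside's generators.

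One may also ask for an analogue of Theorem~\ref{T:main} in $\mathrm{Out}(F_n)$, with fully irreducible elements and stabilizers of free factors. Our proof of Proposition~\ref{P:slow} relies on the distance formula and on the cubical model, so it does not apply there.

\begin{thebibliography}{99}
\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).
\bibitem{BHS} J. Behrstock, M. Hagen, A. Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).
\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).
\bibitem{BM} J. Behrstock, Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. 84 (2011).
\bibitem{BGN} D. Bernardete, M. Gutierrez, Z. Nitecki, \emph{Braids and the Nielsen--Thurston classification}, J. Knot Theory Ramifications 4 (1995).
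\bibitem{Car} S. Caruso, \emph{On the genericity of pseudo-Anosov braids I: rigid braids}, arXiv:1306.3757.
\bibitem{CW} S. Caruso, B. Wiest, \emph{On the genericity of pseudo-Anosov braids II: conjugations to rigid braids}, arXiv:1309.6137.
\bibitem{Ch1} I. Choi, \emph{Pseudo-Anosovs are exponentially generic in mapping class groups}, arXiv:2110.06678.
\bibitem{Ch2} I. Choi, \emph{Counting pseudo-Anosovs as weakly contracting isometries}, arXiv:2408.00603.
\bibitem{Ch3} I. Choi, \emph{Acylindrically hyperbolic groups and counting problems}, arXiv:2504.20985.
\bibitem{CuW} M. Cumplido, B. Wiest, \emph{A positive proportion of elements of mapping class groups is pseudo-Anosov}, arXiv:1703.05044.
\bibitem{Deh} P. Dehornoy, \emph{Combinatorics of normal sequences of braids}, J. Combin. Theory Ser. A 114 (2007).
\bibitem{DMZ} L. Ding, D. Mart\'inez-Granado, A. Zalloum, \emph{Growth tightness and genericity for word metrics from injective spaces}, arXiv:2407.02378.
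\bibitem{DY} L. Ding, W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.
\bibitem{DY2} L. Ding, W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.
\bibitem{EM} E. ElRifai, H. Morton, \emph{Algorithms for positive braids}, Quart. J. Math. Oxford 45 (1994).
\bibitem{EFW} A. Eskin, D. Fisher, K. Whyte, \emph{Coarse differentiation of quasi-isometries I}, Ann. of Math. 176 (2012).
\bibitem{EMR} A. Eskin, H. Masur, K. Rafi, \emph{Large-scale rank of Teichm\"uller space}, Duke Math. J. 166 (2017).
\bibitem{HNT} F. Hivert, J.-C. Novelli, J.-Y. Thibon, \emph{Sur une conjecture de Dehornoy}, C. R. Math. Acad. Sci. Paris 346 (2008).
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{MM1} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).
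\bibitem{MM2} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).
\bibitem{Pet} H. Petyt, \emph{Mapping class groups are quasicubical}, arXiv:2112.10681.
\bibitem{Sta} R. Stanley, \emph{Enumerative combinatorics}, vol. 2, Cambridge Univ. Press, 1999.
\bibitem{Vok} K. Vokes, \emph{Hierarchical hyperbolicity of graphs of multicurves}, arXiv:1711.03080.
\bibitem{Y1} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).
\bibitem{Y2} W. Yang, \emph{Genericity of contracting elements in groups}, Math. Ann. 376 (2020).
\end{thebibliography}

\end{document}
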